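\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tom}{\widetilde\omega}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1.} }{\hfill$\Box$\par\vspace{2ex}}
\begin{document}

\begin{center}
{\Large\bf Sharp Morse Inequalities and Cone Duality\\[1ex] beyond the K\"ahler Case}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1ex}

\noindent{\small{\bf Abstract.} We extend the Boucksom-Demailly-P\u aun-Peternell cone duality theorem to every compact complex manifold, K\"ahler or not, carrying a Hermitian metric $\omega$ with $\partial\bar\partial\omega=\partial\bar\partial\omega^2=0$. Its Gauduchon cone is generated by direct images of $(n-1)$-st powers of such metrics on modifications. To this end we prove the sharp Morse inequality, Demailly's volume formula and the differentiability of the volume for classes that need not be closed. These statements rest on a Morse inequality for the difference of two arbitrary Hermitian metrics on an arbitrary compact complex manifold. The K\"ahler case is a recent theorem of Tosatti. We keep his separation argument and replace his mass concentration, which needs closed forms, by an estimate for an envelope.}

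\section{Introduction}

Throughout, $X$ is a compact connected complex manifold of dimension $n\geq2$. We write $u_f:=u+\ddb f$ for a real $(1,1)$-form $u$ and a function $f$. By a {\it modification} we mean a finite composition of blow-ups with smooth centres. After work of Chiose [Chi16] and Xiao [Xia15], Popovici showed in [Pop16] that the difference of two nef Bott-Chern classes $\{a\},\{b\}$ is big as soon as $\{a\}^n>n\,\{a\}^{n-1}.\{b\}$. His setting was the following:

\vspace{1ex}

$(H)$\hspace{2ex}{\it $X$ carries a Hermitian metric $\omega$ with $\partial\bar\partial\omega=0$ and $\partial\omega\wedge\bar\partial\omega=0$.}

\vspace{1ex}

\noindent Besides K\"ahler manifolds, this covers all compact surfaces, their products with compact K\"ahler manifolds, and three-dimensional nilmanifolds with an invariant pluriclosed metric. It is inherited by submanifolds and modifications.

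Two goals were set out in [Pop16]: the sharp lower bound for the volume of the difference, and the duality theorem conjectured in [BDPP13]. Both were reached by Witt Nystr\"om [WN19] on projective manifolds and by Tosatti [Tos26] on K\"ahler manifolds. A non-K\"ahler manifold satisfying $(H)$ has no big Bott-Chern class ([DP04], [Chi14]), so volumes of closed classes say nothing about its pseudo-effective cone. We overcome this by adding one non-closed direction to the Bott-Chern cohomology.

Fix $\omega$ as in $(H)$. Call a smooth real $(1,1)$-form $a$ {\it admissible} if $da=t\,d\omega$ for a real constant $t$. On a modification $\pi:Y\to X$ we use the same word when $da=t\,\pi^\star d\omega$. By the Leibniz rule,
\begin{equation}\label{eqn:products}
\partial\bar\partial(a_1\wedge\dots\wedge a_k)=0\qquad\mbox{for all admissible forms } a_1,\dots,a_k.
\end{equation}
In particular, an admissible Hermitian metric $\tom$ on $Y$ satisfies $(H)$, and the current $\pi_\star\tom^{n-1}$ has an Aeppli class. If $\omega$ is K\"ahler, the admissible metrics are the K\"ahler ones. Recall that the {\it Gauduchon cone} ${\cal G}_X\subset H^{n-1,n-1}_A(X,\R)$ of [Pop15] is the open convex cone formed by the classes $[\gamma^{n-1}]_A$ of all Gauduchon metrics $\gamma$. Our main result is the following.

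\begin{The}\label{The:duality}
Suppose that $X$ satisfies $(H)$. Let $(\pi,\tom)$ range over the pairs made of a modification $\pi:Y\to X$ and an admissible Hermitian metric on $Y$.

$(i)$ Every class in ${\cal G}_X$ is a limit of classes $[\pi_\star\tom^{n-1}]_A$, and ${\cal G}_X$ is exactly the set of finite non-empty sums of such classes.

$(ii)$ Let $a$ be an admissible form, for instance a closed one. There is a distribution $\psi$ with $a+\ddb\psi\geq0$ if and only if
$$\int_Y\pi^\star a\wedge\tom^{n-1}\geq0\qquad\mbox{for all }(\pi,\tom).$$
\end{The}

We shall deduce this from the properties of a volume function on the finite-dimensional space
$$V:=\{\mbox{admissible forms}\}\,/\,\ddb\, C^\infty(X,\R)=H^{1,1}_{BC}(X,\R)+\R\,\{\omega\}.$$
By (\ref{eqn:products}), intersection numbers $\int_Xa_1\wedge\dots\wedge a_n$ are well defined on $V$. A class $\{a\}\in V$ is {\it pseudo-effective}, resp. {\it big}, if $a_\psi\geq0$, resp. $a_\psi\geq\eps\omega$ with $\eps>0$, for some quasi-psh function $\psi$. It is {\it nef} if it has smooth representatives $\geq-\eps\omega$ for all $\eps>0$. A {\it decomposition} of $\{a\}$ is an identity
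\begin{equation}\label{eqn:decomposition}
\pi^\star a+\ddb g=\tom+[D]
\end{equation}
on a modification $\pi:Y\to X$, where $g$ is quasi-psh, $D$ is an effective $\R$-divisor and $\tom$ is a Hermitian metric, which is then admissible. We put
$$\vol(a):=\sup\int_Y\tom^n,$$
the supremum being over all decompositions, and $\vol(a):=0$ if there is none. Two other quantities make sense for any smooth real $(1,1)$-form $u$ on any $X$:
$$M(u):=\inf_{f\in C^\infty(X,\R)}\int_{\{u_f>0\}}u_f^n,\qquad
W(u):=\inf_\gamma\ \max\Big(0,\int_Xu\wedge\gamma^{n-1}\Big)^n,$$
where $\gamma$ ranges over the Gauduchon metrics with $\int_X\gamma^n=1$. The first is Demailly's infimum of Morse integrals [Dem11]. The second is modelled on Xiao's formula for the volume [Xia17].

\begin{The}\label{The:volume}
Suppose that $X$ satisfies $(H)$.

$(i)$ For all nef classes $\{a\},\{b\}\in V$, we have
$$\vol(a-b)\geq\{a\}^n-n\,\{a\}^{n-1}.\{b\}.$$

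$(ii)$ For all $\{a\}\in V$, we have $\vol(a)=M(a)=W(a)$. This number is positive if and only if $\{a\}$ is big.

$(iii)$ The volume is $C^1$ on the big cone of $V$. If $\{a\}$ is big and $(\pi_k,\omega_k,D_k)$ are decompositions of $\{a\}$ with $\int\omega_k^n\to\vol(a)$, then
$$\frac{d}{dt}\Big|_{t=0}\vol(a+tb)=n\lim_{k\to\infty}\int\pi_k^\star b\wedge\omega_k^{n-1}\quad\mbox{for all }\{b\}\in V,\qquad \lim_{k\to\infty}\int_{D_k}\omega_k^{n-1}=0.$$
\end{The}

The underlying inequality requires neither $(H)$ nor any closedness.

\begin{The}\label{The:morse}
Let $X$ be any compact complex manifold, $\alpha$ a Hermitian metric and $\beta$ a smooth semi-positive $(1,1)$-form on $X$. Put
$$\delta:=\inf\Big\{\int_X\big(\alpha_\varphi^n-n\,\alpha_\varphi^{n-1}\wedge\beta\big)\ :\ \varphi\in C^\infty(X,\R),\ \alpha_\varphi>0\Big\}.$$
Then $M(\alpha-\beta)\geq\delta$. If $\delta>0$ and $\mu>0$ is a smooth volume form of mass $1$, there is a current $T=\alpha-\beta+\ddb\psi\geq0$ whose absolutely continuous part satisfies $T_{ac}^n\geq\delta\mu$ almost everywhere.
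\end{The}

When $\omega$ is K\"ahler, Theorems \ref{The:duality} and \ref{The:volume} are known consequences of [Tos26]. The proof given there concentrates Monge-Amp\`ere mass along a current $\beta+\ddb\psi$ supported on a closed set of measure zero. Such a current can only exist if $d\beta=0$. We use an envelope instead. Envelopes were brought to this problem in [WN19], and were related to Morse integrals on non-K\"ahler manifolds by Ko\l odziej and Tosatti [KT21]. Volumes of non-closed forms, with qualitative bigness criteria, are studied in [GL22] and [BGL24]. The passage from the Morse inequality to differentiability follows Boucksom, Favre and Jonsson [BFJ09], and the final maximisation follows Lehmann and Xiao [LX16].

These results fall short of Conjecture 10.1 of [BDPP13] on arbitrary compact complex manifolds. Without $(H)$, the integral defining $\delta$ depends on $\varphi$, and Monge-Amp\`ere masses can even be unbounded [XZ26]. Nor do we treat the strong form of that conjecture, for which see [LMMQ26].

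We shall use the following four known results. They hold on any compact complex manifold.

\begin{Lem}{\rm([Lam99, Lemme 3.3])}\label{Lem:Lamari}
A smooth real $(1,1)$-form $u$ satisfies $u_\psi\geq0$ for some distribution $\psi$ if and only if $\int_Xu\wedge\gamma^{n-1}\geq0$ for all Gauduchon metrics $\gamma$.
\end{Lem}

\begin{The}{\rm([TW10])}\label{The:TW}
Given a Hermitian metric $\alpha$ and a smooth volume form $\rho>0$, there are a smooth function $\varphi$ and a constant $c>0$ with $\alpha_\varphi>0$ and $\alpha_\varphi^n=c\,\rho$.
\end{The}

\begin{The}{\rm([CZ19])}\label{The:CZ}
Given a Hermitian metric $\alpha$ and a smooth function $f$, the largest $\alpha$-psh function $\varphi\leq f$ is of class $C^{1,1}$.
\end{The}

\begin{The}{\rm([Dem92], [Bou02, Section 2])}\label{The:reg}
Let $\omega$ be a Hermitian metric, $u$ a smooth real $(1,1)$-form and $\psi$ a quasi-psh function with $u_\psi\geq0$. There are quasi-psh functions $\psi_k$ and numbers $\eps_k\downarrow0$ such that:

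$(a)$ $\psi_k$ is smooth off the zero set $Z_k$ of a coherent ideal ${\cal I}_k$, and locally $\psi_k=c_k\log\sum_j|g_j|^2+O(1)$, where $c_k>0$ and the $g_j$ generate ${\cal I}_k$;

$(b)$ $u_{\psi_k}\geq-\eps_k\omega$, and the Lelong numbers of $\psi_k$ are at most those of $\psi$;

$(c)$ $u_{\psi_k}\to(u_\psi)_{ac}$ almost everywhere.

\noindent In particular, the $\psi_k$ are smooth if $\psi$ is bounded.
\end{The}

\section{Tosatti's separation argument}\label{section:separation}

This section explains how a lower bound for $M(u)$ produces a current. The two steps come from the K\"ahler case: the first is used by Liu, Ma, Marinescu and Qin in [LMMQ26, Proposition 5.3], and the second is a variant of [Tos26, Proposition 2.3]. We give the proofs because we need them for non-closed forms. Here $X$ is arbitrary and $u$ is any smooth real $(1,1)$-form.

\begin{Lem}\label{Lem:MW}
We have $M(u)\leq W(u)$.
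\end{Lem}

\begin{pf}
Let $\gamma$ be a Gauduchon metric of volume $1$ and let $c:=\int_Xu\wedge\gamma^{n-1}$. The elliptic operator $f\mapsto\ddb f\wedge\gamma^{n-1}$ has index zero, its kernel consists of the constants, and its values have integral zero. So its image is the whole space of forms of integral zero, and we can solve $u_f\wedge\gamma^{n-1}=c\,\gamma^n$. If $c\leq0$, the set $\{u_f>0\}$ is empty. If $c>0$, the arithmetic-geometric inequality gives $u_f^n\leq c^n\gamma^n$ on this set. Thus $M(u)\leq\max(0,c)^n$.
\end{pf}

\begin{Lem}\label{Lem:HB}
Suppose that $w:=W(u)>0$, and let $\mu>0$ be a smooth volume form of mass $1$. There is a current $T=u_\psi\geq0$ with $T_{ac}^n\geq w\mu$ almost everywhere.
\end{Lem}

\begin{pf}
Let $E$ be the Fr\'echet space of smooth real $(n-1,n-1)$-forms and let $F\subset E$ be the kernel of $\partial\bar\partial$. Any positive definite $\Gamma\in E$ equals $\gamma^{n-1}$ for a unique Hermitian metric $\gamma$. Put
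$$p(\Gamma):=\int_X\Big(\frac{w\mu}{\gamma^n}\Big)^{1/n}\gamma^n.$$
In coordinates, the integrand is a fixed positive function times $(\det\Gamma)^{1/n}$. So $p$ is concave and continuous, and
$$U:=\{(\Gamma,s)\in E\times\R\ :\ \Gamma>0,\ s<p(\Gamma)\}$$
is convex and open. If $\Gamma=\gamma^{n-1}\in F$, H\"older's inequality and the definition of $w$ give
$$p(\Gamma)\leq w^{1/n}\Big(\int_X\gamma^n\Big)^{1-1/n}\leq\int_Xu\wedge\Gamma.$$
Hence $U$ misses the graph of the linear form $\Gamma\mapsto\int_Xu\wedge\Gamma$ on $F$. By the Hahn-Banach theorem, some closed hyperplane contains this graph and misses $U$. Since $F$ contains positive definite forms [Gau77], the hyperplane cannot contain $\{0\}\times\R$. It is therefore the graph of a real $(1,1)$-current $T$, and
\begin{equation}\label{eqn:HB}
\int_XT\wedge\Gamma\geq p(\Gamma)\ \mbox{ for }\Gamma>0,\qquad\int_X(T-u)\wedge\Gamma=0\ \mbox{ for }\Gamma\in F.
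\end{equation}
The first property shows that $T\geq0$. The second shows that $T-u$ is closed and pairs trivially with $H_A^{n-1,n-1}(X,\R)$. By the duality between Bott-Chern and Aeppli cohomology, $T=u+\ddb\psi$, and $\psi$ is quasi-psh because $T\geq0$.

By continuity, the inequality in (\ref{eqn:HB}) extends to $\Gamma=\chi\,\gamma^{n-1}$, where $\chi\geq0$ is a test function in a chart and $\gamma>0$ has constant coefficients. Taking a countable dense set of such $\gamma$, we find that at almost every point
$$T_{ac}\wedge\gamma^{n-1}\geq\Big(\frac{w\mu}{\gamma^n}\Big)^{1/n}\gamma^n\qquad\mbox{for all }\gamma>0.$$
For $\gamma>T_{ac}$, the left-hand side is at most $\gamma^n$, so $\gamma^n\geq w\mu$. Now let $\gamma$ decrease to $T_{ac}$.
\end{pf}

\section{Estimates for the envelope}\label{section:envelope}

We now depart from the method of [Tos26]. The starting point is a familiar pointwise inequality.

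\begin{Lem}\label{Lem:pointwise}
Let $A,B$ be semi-positive $(1,1)$-forms at a point. Then $A^n-n\,A^{n-1}\wedge B$ is at most $(A-B)^n$ if $A-B>0$, and at most $0$ otherwise.
\end{Lem}

\begin{pf}
This is clear if $A$ is degenerate. Otherwise, let $\lambda_1,\dots,\lambda_n\geq0$ be the eigenvalues of $B$ with respect to $A$. Our expression equals $(1-\sum_j\lambda_j)\,A^n$. It is non-positive if some $\lambda_j\geq1$. If all $\lambda_j<1$, then $1-\sum_j\lambda_j\leq\prod_j(1-\lambda_j)$.
\end{pf}

To bound a Morse integral of $\alpha-\beta$, we take the envelope with respect to $\alpha$. It always exists and is regular, whatever the positivity of $\alpha-\beta$.

\begin{Lem}\label{Lem:envelope}
Let $\alpha,\beta$ be as in Theorem \ref{The:morse}, let $f$ be smooth and let $v:=(\alpha-\beta)_f$. The largest $\alpha$-psh function $\varphi\leq f$ satisfies
$$\alpha_\varphi^n-n\,\alpha_\varphi^{n-1}\wedge\beta\leq{\bf 1}_{\{v>0\}}\,v^n\qquad\mbox{almost everywhere.}$$
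\end{Lem}

\begin{pf}
By Theorem \ref{The:CZ}, $\varphi$ is $C^{1,1}$. So it has a second order Taylor expansion almost everywhere, and $\alpha_\varphi\geq0$ almost everywhere. The second derivatives of $\varphi-f$ vanish almost everywhere on $\{\varphi=f\}$. There we have $\alpha_\varphi-\beta=v$, and Lemma \ref{Lem:pointwise} applies.

It remains to see that $\alpha_\varphi^n=0$ almost everywhere on $\{\varphi<f\}$. Suppose that $\varphi(x)<f(x)$, that $\varphi$ has a Taylor polynomial $Q$ of order two in coordinates $z$ centred at $x$, and that $\alpha_\varphi(x)>0$. Choose $\eps>0$ small and then $r>0$ small. The function
$$Q_r:=Q-\eps|z|^2+\eps r^2/2$$
is $\alpha$-psh and less than $f$ near $\{|z|\leq r\}$, and is less than $\varphi$ near $\{|z|=r\}$. Replacing $\varphi$ by $\max(\varphi,Q_r)$ on the ball gives an $\alpha$-psh function $\leq f$ which exceeds $\varphi$ at $x$. This is a contradiction.
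\end{pf}

\begin{pf}[End of proof of Theorem \ref{The:morse}]
Keep the notation of Lemma \ref{Lem:envelope}. Take a partition of unity $(\chi_j)$ subordinate to charts, mollifiers $\rho_r$ in these charts, and put $\varphi_r:=\sum_j\chi_j\,(\varphi*\rho_r)$. Since $\varphi*\rho_r\to\varphi$ in $C^1$ and $\sum_j\chi_j=1$, we have
$$\ddb\varphi_r=\sum_j\chi_j\,(\ddb\varphi)*\rho_r+o(1)$$
uniformly as $r\to0$. So the forms $\alpha_{\varphi_r}$ are uniformly bounded, converge to $\alpha_\varphi$ almost everywhere, and are $\geq-\eps_r\alpha$ with $0<\eps_r\to0$. For small $r$, the function $(1-2\eps_r)\varphi_r$ competes in the definition of $\delta$. Dominated convergence gives
$$\delta\leq\int_X\big(\alpha_\varphi^n-n\,\alpha_\varphi^{n-1}\wedge\beta\big)\leq\int_{\{v>0\}}v^n.$$
As $f$ is arbitrary, $M(\alpha-\beta)\geq\delta$. Lemmas \ref{Lem:MW} and \ref{Lem:HB} provide the current.
\end{pf}

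\section{Estimates for the volume}\label{section:volume}

From now on, $(X,\omega)$ satisfies $(H)$. On any modification $\pi:Y\to X$, the usual construction for blow-ups gives an effective exceptional $\R$-divisor $E$, a quasi-psh function $g$ and a Hermitian metric $\omega_Y$ with
\begin{equation}\label{eqn:omegaY}
\pi^\star\omega+\ddb g=\omega_Y+[E].
\end{equation}
Since $d\omega_Y=\pi^\star d\omega$, the pair $(Y,\omega_Y)$ satisfies $(H)$, and its admissible forms are those defined in the introduction. So everything we prove on $X$ also holds on $Y$.

\begin{Lem}\label{Lem:Fujita}
If $a$ is admissible and $T=a_\psi\geq0$, then $\vol(a+\eps\omega)\geq\int_XT_{ac}^n$ for every $\eps>0$. Consequently, $\vol(a+\eps\omega)\geq W(a)$ for every admissible $a$.
\end{Lem}

\begin{pf}
Apply Theorem \ref{The:reg} and put $T_k:=a_{\psi_k}+\frac\eps2\,\omega$, which is positive for large $k$. By Fatou's lemma,
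$$\liminf_{k\to\infty}\int_{X\setminus Z_k}T_k^n\geq\int_XT_{ac}^n.$$
Fix a large $k$ and a modification $\pi:Y\to X$ that principalises ${\cal I}_k$. The Poincar\'e-Lelong formula gives $\pi^\star T_k=[D]+b_h$. Here $D$ is an effective $\R$-divisor, $b$ is an admissible form, $h$ is a bounded quasi-psh function and $b_h\geq0$.

Apply Theorem \ref{The:reg} again, this time to $h$. We get smooth functions $h_j$ such that $\tom_j:=b_{h_j}+\frac\eps2\,\omega_Y$ is a Hermitian metric for large $j$. By (\ref{eqn:omegaY}), the triple $(\pi,\tom_j,D+\frac\eps2E)$ is a decomposition of $\{a+\eps\omega\}$. By Fatou's lemma,
$$\vol(a+\eps\omega)\geq\liminf_{j\to\infty}\int_Y\tom_j^n\geq\int_Y(b_h)_{ac}^n=\int_{X\setminus Z_k}T_k^n.$$
This proves the first claim. The second follows from it and Lemma \ref{Lem:HB}.
\end{pf}

\begin{pf}[Proof of Theorem \ref{The:volume} $(i)$]
Given $\eps>0$, choose Hermitian metrics $\alpha\in\{a+\eps\omega\}$ and $\beta\in\{b+2\eps\omega\}$. By (\ref{eqn:products}), the integral in Theorem \ref{The:morse} is independent of $\varphi$. That theorem, with Lemmas \ref{Lem:MW} and \ref{Lem:Fujita}, gives
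$$\vol(a-b)\geq W(\alpha-\beta)\geq M(\alpha-\beta)\geq\{a+\eps\omega\}^n-n\,\{a+\eps\omega\}^{n-1}.\{b+2\eps\omega\}.$$
Let $\eps\downarrow0$.
\end{pf}

\begin{Lem}\label{Lem:volM}
For every admissible form $a$, we have $\vol(a)\leq M(a)$.
\end{Lem}

\begin{pf}
Take a decomposition (\ref{eqn:decomposition}) and a smooth function $f$. With $v:=a_f$ and $h:=g-f\circ\pi$, we have $\pi^\star v+\ddb h=\tom+[D]$. The function $h$ is smooth off the support of $D$ and tends to $-\infty$ along it.

The form ${\bf 1}_{\{v>0\}}v^n$ is continuous. So for any $\eps>0$ there is a smooth volume form $\rho$ on $Y$ with
$$\rho>\pi^\star({\bf 1}_{\{v>0\}}v^n),\qquad\int_Y\rho\leq\int_{\{v>0\}}v^n+\eps.$$
Solve $\tom_\varphi^n=c\,\rho$ by Theorem \ref{The:TW}. The function $\varphi+h$ attains its maximum at a point $y$ off the support of $D$, and at $y$
$$0<\tom_\varphi=\pi^\star v+\ddb(\varphi+h)\leq\pi^\star v.$$
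Hence $v>0$ at $\pi(y)$, and $c\,\rho\leq\pi^\star v^n<\rho$ at $y$. Thus $c<1$. By (\ref{eqn:products}),
$$\int_Y\tom^n=\int_Y\tom_\varphi^n=c\int_Y\rho\leq\int_{\{v>0\}}v^n+\eps.$$
The decomposition, $f$ and $\eps$ being arbitrary, the lemma follows.
\end{pf}

The important feature of the next estimate is that its constant does not depend on the modification.

\begin{Lem}\label{Lem:quadratic}
Let $a,b$ be admissible forms with $a\leq K\omega$ and $-s\omega\leq b\leq s\omega$, where $K>0$ and $0\leq s\leq1$. Every decomposition $(\pi,\tom,D)$ of $\{a\}$ satisfies
\begin{equation}\label{eqn:mixed}
\int_Y\tom^j\wedge\pi^\star\omega^{n-j}\leq K^j\int_X\omega^n\qquad(0\leq j\leq n)
\end{equation}
and, with $C:=2n(n-1)(K+1)^{n-2}\int_X\omega^n$,
\begin{equation}\label{eqn:quadratic}
\vol(a+b)\geq\int_Y\tom^n+n\int_Y\pi^\star b\wedge\tom^{n-1}-Cs^2.
\end{equation}
\end{Lem}

\begin{pf}
We omit the symbol $\pi^\star$. For $j<n$, the form $\Gamma:=\tom^j\wedge\omega^{n-1-j}$ is semi-positive and $\partial\bar\partial$-closed. Pairing it with (\ref{eqn:decomposition}) gives
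$$\int_Y\tom\wedge\Gamma=\int_Ya\wedge\Gamma-\int_D\Gamma\leq K\int_Y\omega\wedge\Gamma,$$
and (\ref{eqn:mixed}) follows by induction on $j$.

Write $\tom+b=\alpha-\beta$ with $\alpha:=\tom+s\omega$ and $\beta:=s\omega-b$, so that $0\leq\beta\leq2s\omega$. Expanding and using (\ref{eqn:mixed}), we get
\begin{eqnarray*}
\int_Y\alpha^n&\geq&\int_Y\tom^n+ns\int_Y\tom^{n-1}\wedge\omega,\\
\int_Y\alpha^{n-1}\wedge\beta&\leq&\int_Y\tom^{n-1}\wedge(s\omega-b)+2s\,\big((K+s)^{n-1}-K^{n-1}\big)\int_X\omega^n.
\end{eqnarray*}
By Theorem \ref{The:volume} $(i)$ on $Y$, the volume of $\tom+b$ is at least the right-hand side of (\ref{eqn:quadratic}). Finally, any decomposition of $\{\tom+b\}$ gives one of $\{a+b\}$ with the same metric, by adding the pull-back of $D$ to its divisor.
\end{pf}

\begin{pf}[End of proof of Theorem \ref{The:volume}]
By (\ref{eqn:mixed}), the middle term of (\ref{eqn:quadratic}) is $O(s)$, uniformly in the decomposition. So $\vol(a+b)\geq\vol(a)-C's$, where $C'$ depends only on $n$, $K$ and $\int_X\omega^n$. (This is trivial if $\{a\}$ has no decomposition.) The volume is finite by Lemma \ref{Lem:volM}. Choosing representatives that depend linearly on the class, we see that it is locally Lipschitz on $V$.

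Lemmas \ref{Lem:volM}, \ref{Lem:MW} and \ref{Lem:Fujita} give
$$\vol(a)\leq M(a)\leq W(a)\leq\vol(a+\eps\omega),$$
and letting $\eps\downarrow0$ proves the equalities in $(ii)$. If $\vol(a)>0$, the direct image of a decomposition shows that $\{a\}$ is big. Conversely, if $a_\psi\geq2\eps\omega$, then Lemma \ref{Lem:Fujita} applied to $a-\eps\omega$ gives $\vol(a)\geq\eps^n\int_X\omega^n>0$. This proves $(ii)$.

Now let $\{a\}$ and $(\pi_k,\omega_k,D_k)$ be as in $(iii)$. By (\ref{eqn:mixed}), the linear forms
$$\lambda_k(b):=\int\pi_k^\star b\wedge\omega_k^{n-1}$$
are bounded in $V^\star$. By (\ref{eqn:quadratic}), any limit point $\lambda$ satisfies
$$\vol(a+b)\geq\vol(a)+n\,\lambda(b)-O(\|b\|^2)$$
for small $\{b\}\in V$. On the other hand, $\vol^{1/n}=W^{1/n}$ is an infimum of linear forms on the open convex big cone, hence concave there. So there is $\lambda'\in V^\star$ with
$$\vol(a+b)\leq\big(\vol(a)^{1/n}+\lambda'(b)\big)^n$$
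for small $\{b\}$. The two bounds agree at $b=0$, so their linear terms agree. Thus $\vol$ is differentiable at $\{a\}$, with differential $n\lambda$. In particular, $\lambda$ is the only limit point and $\lambda_k\to\lambda$. A differentiable concave function is $C^1$, so $\vol$ is $C^1$ on the big cone.

Since $\vol$ is homogeneous of degree $n$, Euler's identity gives $\lambda(a)=\vol(a)$. Therefore $\int_{D_k}\omega_k^{n-1}=\lambda_k(a)-\int\omega_k^n$ tends to $0$.
\end{pf}

\begin{pf}[End of proof of Theorem \ref{The:duality}]
Let ${\cal E}\subset V$ be the pseudo-effective cone. It is closed by Lemma \ref{Lem:Lamari}. We first observe that if $\pi:Y\to X$ is a modification and $\gamma$ is a Gauduchon metric on $Y$, then
\begin{equation}\label{eqn:strict}
\int_Y\pi^\star a\wedge\gamma^{n-1}>0\qquad\mbox{for all }\{a\}\in{\cal E}\setminus\{0\}.
\end{equation}
Indeed, if $a_\psi\geq0$, this integral is the mass of the positive current $\pi^\star a+\ddb(\psi\circ\pi)$. If it vanishes, then $a_\psi=0$, so $\psi$ is smooth and $\{a\}=0$.

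Fix a Gauduchon metric $\gamma$ on $X$ and put $\ell(b):=\int_Xb\wedge\gamma^{n-1}$ for $\{b\}\in V$. By (\ref{eqn:strict}), the slice ${\cal E}\cap\{\ell=1\}$ is compact. The volume attains its maximum on this slice at some class $\{a\}$. The slice contains a positive multiple of $\{\omega\}$, so the maximum is positive and $\{a\}$ is big. Since the big cone is open, the differential of $\vol$ at $\{a\}$ is a multiple of $\ell$. By Euler's identity, it equals $n\vol(a)\,\ell$. After rescaling $\{a\}$, we may assume that it equals $n\ell$. Theorem \ref{The:volume} $(iii)$ then provides modifications $\pi_k$ and admissible metrics $\omega_k$ with
\begin{equation}\label{eqn:limit}
\int_Xb\wedge\gamma^{n-1}=\lim_{k\to\infty}\int\pi_k^\star b\wedge\omega_k^{n-1}\qquad\mbox{for all }\{b\}\in V.
\end{equation}

The condition in $(ii)$ is necessary by (\ref{eqn:strict}), since admissible metrics are Gauduchon. It is sufficient by (\ref{eqn:limit}) and Lemma \ref{Lem:Lamari}.

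Restricted to closed forms $b$, formula (\ref{eqn:limit}) says that $[(\pi_k)_\star\omega_k^{n-1}]_A\to[\gamma^{n-1}]_A$. This is the first claim in $(i)$. Let ${\cal M}$ be the convex cone of finite non-empty sums of classes $[\pi_\star\tom^{n-1}]_A$. By (\ref{eqn:strict}), it lies in the interior of the dual of the cone ${\cal E}\cap H^{1,1}_{BC}(X,\R)$. That dual is $\overline{{\cal G}_X}$ by Lemma \ref{Lem:Lamari}, so ${\cal M}\subset{\cal G}_X$. We have just seen that ${\cal M}$ is dense in ${\cal G}_X$. In finite dimension, a dense convex subset of an open convex set is the whole set. Hence ${\cal M}={\cal G}_X$.
\end{pf}

\vspace{2ex}

\noindent{\bf References}

{\small\setlength{\parindent}{0pt}\setlength{\parskip}{1ex}

[BDPP13]\, S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell --- {\it The Pseudo-effective Cone of a Compact K\"ahler Manifold and Varieties of Negative Kodaira Dimension} --- J. Alg. Geom. {\bf 22} (2013).

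[BFJ09]\, S. Boucksom, C. Favre, M. Jonsson --- {\it Differentiability of Volumes of Divisors and a Problem of Teissier} --- J. Alg. Geom. {\bf 18} (2009).

[BGL24]\, S. Boucksom, V. Guedj, C. H. Lu --- {\it Volumes of Bott-Chern Classes} --- arXiv e-print, 2024.

[Bou02]\, S. Boucksom --- {\it On the Volume of a Line Bundle} --- Internat. J. Math. {\bf 13} (2002).

[Chi14]\, I. Chiose --- {\it Obstructions to the Existence of K\"ahler Structures on Compact Complex Manifolds} --- Proc. Amer. Math. Soc. {\bf 142} (2014).

[Chi16]\, I. Chiose --- {\it The K\"ahler Rank of Compact Complex Manifolds} --- J. Geom. Anal. {\bf 26} (2016).

[CZ19]\, J. Chu, B. Zhou --- {\it Optimal Regularity of Plurisubharmonic Envelopes on Compact Hermitian Manifolds} --- Sci. China Math. {\bf 62} (2019).

[Dem92]\, J.-P. Demailly --- {\it Regularization of Closed Positive Currents and Intersection Theory} --- J. Alg. Geom. {\bf 1} (1992).

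[Dem11]\, J.-P. Demailly --- {\it A Converse to the Andreotti-Grauert Theorem} --- Ann. Fac. Sci. Toulouse Math. {\bf 20} (2011).

[DP04]\, J.-P. Demailly, M. P\u aun --- {\it Numerical Characterization of the K\"ahler Cone of a Compact K\"ahler Manifold} --- Ann. of Math. {\bf 159} (2004).

[Gau77]\, P. Gauduchon --- {\it Le th\'eor\`eme de l'excentricit\'e nulle} --- C. R. Acad. Sci. Paris {\bf 285} (1977).

[GL22]\, V. Guedj, C. H. Lu --- {\it Quasi-plurisubharmonic Envelopes 2: Bounds on Monge-Amp\`ere Volumes} --- Algebr. Geom. {\bf 9} (2022).

[KT21]\, S. Ko\l odziej, V. Tosatti --- {\it Morse-type Integrals on Non-K\"ahler Manifolds} --- Pure Appl. Math. Q. {\bf 17} (2021).

[Lam99]\, A. Lamari --- {\it Courants k\"ahl\'eriens et surfaces compactes} --- Ann. Inst. Fourier {\bf 49} (1999).

[LMMQ26]\, B. Liu, X. Ma, G. Marinescu, X. Qin --- {\it Strong Transcendental Holomorphic Morse Inequality on Compact K\"ahler Manifolds} --- arXiv:2612.11167.

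[LX16]\, B. Lehmann, J. Xiao --- {\it Convexity and Zariski Decomposition Structure} --- Geom. Funct. Anal. {\bf 26} (2016).

[Pop15]\, D. Popovici --- {\it Aeppli Cohomology Classes Associated with Gauduchon Metrics on Compact Complex Manifolds} --- Bull. Soc. Math. France {\bf 143} (2015).

[Pop16]\, D. Popovici --- {\it Sufficient Bigness Criterion for Differences of Two Nef Classes} --- Math. Ann. {\bf 364} (2016).

[Tos26]\, V. Tosatti --- {\it Transcendental Morse Inequality on K\"ahler Manifolds} --- arXiv:2608.30153.

[TW10]\, V. Tosatti, B. Weinkove --- {\it The Complex Monge-Amp\`ere Equation on Compact Hermitian Manifolds} --- J. Amer. Math. Soc. {\bf 23} (2010).

[WN19]\, D. Witt Nystr\"om --- {\it Duality between the Pseudoeffective and the Movable Cone on a Projective Manifold} (with an appendix by S. Boucksom) --- J. Amer. Math. Soc. {\bf 32} (2019).

[Xia15]\, J. Xiao --- {\it Weak Transcendental Holomorphic Morse Inequalities on Compact K\"ahler Manifolds} --- Ann. Inst. Fourier {\bf 65} (2015).

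[Xia17]\, J. Xiao --- {\it Characterizing Volume via Cone Duality} --- Math. Ann. {\bf 369} (2017).

[XZ26]\, M. Xia, K. Zhang --- {\it A Counterexample to the Bounded Mass Property} --- arXiv:2608.21053.

}

\end{document}
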